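\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\F}{\mathscr F}
\newcommand{\G}{\mathscr G}
\newcommand{\M}{\mathcal M}
\newcommand{\Ball}{\mathbb B}
\newcommand{\ee}{\mathbf e}
\renewcommand{\P}{\mathsf P}
\newcommand{\E}{\mathsf E}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[A phase transition for filtering]{A phase transition for filtering of the exclusion process with applications to stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symmetric exclusion process on a ring of $L$ sites is observed in white noise. The optimal filter is shown to undergo the charge sharpening transition predicted in the physics of monitored quantum circuits. For small noise it identifies the conserved number of particles in time $O(\log L)$, while for large noise it needs time of order $L$. A Furstenberg-Khasminskii formula expresses the stability index of the filter as an entropy rate. The index is bounded away from zero in the first phase and vanishes almost as $1/L$ in the second.
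\end{abstract}
\maketitle

\section{Introduction}

Let $X=(X_t)_{t\ge0}$ be the symmetric exclusion process on the ring $\Z_L$, $L\ge 3$. This is the Markov chain on $\{0,1\}^{\Z_L}$ in which the contents of any two neighbouring sites are exchanged at rate one. Its generator is denoted by $\Lambda$, and $X_0$ is uniformly distributed. Each site is watched through its own channel,
\begin{equation}\label{Y}
Y_t(x)=\int_0^tX_s(x)ds+\sigma W_t(x),\qquad x\in\Z_L,
\end{equation}
where $\sigma>0$ and the Brownian motions $W(x)$ are independent of each other and of $X$.

The conditional distribution $\pi_t$ of $X_t$ given $\F^Y_t=\sigma\{Y_s,s\le t\}$ solves the Wonham equation \cite{W}
\begin{equation}\label{W}
d\pi_t=\Lambda^*\pi_tdt+\sigma^{-2}\sum_x\big(\diag(\pi_t)-\pi_t\pi_t^*\big)h_x\big(dY_t(x)-\pi_t(h_x)dt\big),
\end{equation}
where $h_x$ is the occupation number of the site $x$. We write $\pi(h)$ for the vector with entries $\pi(h_x)$ and $\|\cdot\|$ for the Euclidean norm. The symbol $|\cdot|$ stands for the $\ell_1$-norm of a vector and for the cardinality of a set. Constants $C$ do not depend on $L$ and $t$.

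The number of particles $N=|X_t|$ is conserved. The crude estimate $t^{-1}\sum_xY_t(x)$ has standard error $\sigma\sqrt{L/t}$, so $N$ can always be learned in time of order $\sigma^2L$. The question is whether the optimal filter does essentially better by keeping track of individual particles. Its performance is measured by the probability of a correct decision and by the \emph{stability index},
$$
\mathcal P(t)=\E\max_n\P(N=n|\F^Y_t),\qquad
\gamma=\lim_{t\to\infty}\frac1t\log|\pi_t-\pi^N_t|.
$$
Here $\pi^n$ solves \eqref{W} from the uniform distribution on the configurations with $n$ particles, so $\pi^N$ is the filter that was told the value of $N$.

The question arose in the study of monitored quantum circuits with a conserved charge, which for large local dimension reduce to filtering of the exclusion process. Agrawal et al.\ \cite{Ag} and Barratt et al.\ \cite{Ba1,Ba2} predicted a \emph{charge sharpening transition} of Kosterlitz-Thouless type. It separates a ``sharp'' phase, where $N$ is learned in time of order $\log L$, from a ``fuzzy'' phase, where this takes time of order $L$. The prediction rests on replica field theory and simulations, and to the best of our knowledge the existence of the fuzzy phase has not been proved. Our main result establishes both phases.

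\begin{thm}\label{thm1}
There are constants $0<\sigma_0<\sigma_1<\infty$ and $C$ such that for all $L\ge3$ and $t\ge1$
\begin{align}
&\mathcal P(t)\ge 1-Le^{-t},&&\text{if }\sigma\le\sigma_0,\label{sharp}\\
&\mathcal P(t)\le C\sqrt{t/L},&&\text{if }\sigma\ge\sigma_1.\label{fuzzy}
\end{align}
\end{thm}

For fixed $\sigma$ and $t\le L$, the order in \eqref{fuzzy} is attained by rounding the crude estimate. The transition is also visible on the infinite time horizon.

\begin{thm}\label{thm2}
The limit $\gamma$ exists a.s., is a function of $N$, and satisfies $\gamma\le-1/(2\sigma^2L)$. If $\sigma\le\sigma_0$, then $\gamma\le-1$. For every $\eps>0$ there are $\sigma_\eps$ and $C_\eps$ such that
\begin{equation}\label{gapless}
\E|\gamma|\le C_\eps L^{-1+\eps}\qquad\text{for all }\sigma\ge\sigma_\eps,\ L\ge3.
\end{equation}
\end{thm}

We follow the approach of Chigansky \cite{Ch}. There the growth rates of the Zakai equation are written as averages over the signal-filtering pair, and the signal is then removed from the averages because the filter is its conditional law. Here this turns $|\gamma|$ into the entropy cost of one additional particle. We bound this cost by matching the conditional law of $N$, given suitable side information, with a conditional law in a model of \emph{independent} integer variables. In that model a particle can be added by a Fourier multiplier that depends very little on each variable.

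Theorem \ref{thm1} is proved in Section \ref{sec2}. In Section \ref{sec3} we review related work and combine the same construction with the Furstenberg-Khasminskii formula to prove Theorem \ref{thm2}.

\section{The proof of Theorem \ref{thm1}}\label{sec2}

\subsection{Small noise}
This part is a Peierls argument of the kind used in \cite{DKLP}. Fix $\Delta\le1/2$ and let $J=\lfloor t/\Delta\rfloor\ge t$. The signal defines an integer flow $F$ on a cylindrical square grid. The vertical edges of the layer $j=0,\dots,J-1$ carry $X_{j\Delta}(x)$. The horizontal edges between the layers $j$ and $j+1$ carry the net particle currents during $[j\Delta,(j+1)\Delta]$. This flow is divergence free and its flux through each layer is $N$.

Let $\hat F$ vanish on the horizontal edges, and on the vertical ones let it be the indicator of $\{Y_{(j+1)\Delta}(x)-Y_{j\Delta}(x)>\Delta/2\}$. Call an edge \emph{suspect} if, during its time step, one of its sites takes part in an exchange or has an increment of $\sigma W$ of modulus at least $\Delta/2$. On all other edges $\hat F=F$. The suspect edges form a field with a fixed range of dependence. Its density $\delta$ is arbitrarily small if first $\Delta$ and then $\sigma$ are small.

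Estimate $N$ by the flux of a divergence free integer flow $F'$ minimizing $|F'-\hat F|$. If the estimate is wrong, then $F'-F$ carries at least one unit along some self-avoiding path between the two ends of the cylinder. Removing this unit from $F'$ lowers the cost by one on each edge that is not suspect, and raises it by at most one on the others. So at least half of the edges of the path are suspect. The probability that such a path exists is at most $L\sum_{i\ge J}3^i2^i\delta^{i/C}\le Le^{-J}$ for small $\delta$. This proves \eqref{sharp}.

\subsection{Large noise: reduction to independent variables}
Fix $\eps\in(0,1/100)$ and put
$$
m=3000,\qquad q=30000/\eps,\qquad \eta=L^{-20}.
$$
We shall choose, in this order, a large $r_0$, a large integer $K$, a large even $R$, and a lower bound on $\sigma\ge 1$. Put $K'=10^5K$. We may assume that $L$ is large in terms of $\eps,r_0,K,R$.

Let $t=JR^2\le2L^4$ with an integer $J\ge1$. Divide the ring into consecutive arcs $I_i$, $i\in\Z_{2\ell}$, of lengths $R$ or $R+1$, and divide $[0,t]$ into the \emph{periods} $[jR^2,(j+1)R^2]$. A \emph{hub} is a pair $v=(i,j)$ with $0\le j<J$ and $i+j$ even. It occupies the arc $H_v=I_{i-1}\cup I_i$ during the period $j$.

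For each $i$ and $0\le j\le J$ there is an \emph{edge}, directed from the hub containing $I_i$ in the period $j-1$ to the hub containing it in the period $j$. The bottom edges ($j=0$) and the top edges ($j=J$) have a loose end. Let $E$ be the set of edges, so that $|E|\le L^5$. For $z\in\Z^E$ let $\Div z$ be its divergence at the hubs and let $\Phi(z)$ be its sum over the bottom edges.

Distances $d(\cdot,\cdot)$ on $\Z_{2\ell}\times\Z$ are taken in the maximum norm. A set $S$ of hubs is \emph{scattered} if its diameter is at most $\ell$ and $\sum_{v'\in S\setminus\{v\}}d(v,v')^{-1/2}\le1/10$ for all $v\in S$.

\begin{lem}\label{hubs}
The pair $(X,Y)$ can be constructed together with a $\sigma$-algebra $\G\supset\F^Y_t$, a random vector $z\in\Z^E$, and $\G$-measurable functions $\omega_v\ge0$ of the four coordinates adjacent to $v$, with the following properties.
\begin{enumerate}
\item[(a)] The variables $\Div z$ and $N-\Phi(z)$ are $\G$-measurable. Given $\G$, the law of $z$ is proportional to $\prod_v\omega_v$ on the vectors with this divergence.
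\item[(b)] Let $u_v$ be i.i.d.\ uniform on $[0,1]$, independent of the above. Call $v$ \emph{bad} if
$$
u_v\omega_v(z)>\min\{\omega_v(z'):\|z'-z\|_\infty\le2K'\}.
$$
For any $\delta>0$, if $R$ and then $\sigma$ are large enough, every scattered $S$ consists of bad hubs with probability at most $\delta^{|S|}$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The signal.} Put a Poisson clock of rate $2$ on each bond and attach a fair coin to each tick. At the beginning of a period start a \emph{line} at every site. The two lines at the ends of a bond trade places at the ticks showing heads.

Split $H_v$ into its last $R/2$ sites $S_v$ and the remainder $M_v$, and choose independent uniform injections $\tau_v:S_v\to M_v$. The lines starting at $y$ and $\tau_v(y)$ are \emph{partners}. For each pair of partners, reverse the coin at the first tick in the period on a bond that joins them. Let $X$ move according to the modified coins. Each reversal is determined by the clocks, the injections and the earlier coins. Hence, given the clocks and the injections, the modified coins are independent and fair, and $X$ has the right law. The contents of the sites ride on the lines, except that partners exchange their contents at the reversed tick.

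\emph{The observations.} Given the clocks, the path of $X(x)$ during a period is one of at most $2^{i+1}$ functions, where $i$ is the number of ticks next to $x$. For each of them, the law of the increments of $Y(x)$ is within total variation distance $R/\sigma$ of that of $\sigma W(x)$. So these laws have a common component of mass $1-\varpi$, where $\varpi=\min(1,2^{i+1}R/\sigma)$. \emph{Mark} the site in this period with probability $\varpi$, independently of everything else given the clocks. Sample the increments from the common component at unmarked sites and from the residual one at marked sites. Then $Y$ satisfies \eqref{Y}, and it depends on $X$ only through the clocks and the marked paths. For fixed $R$, the probability of a mark tends to zero as $\sigma\to\infty$.

\emph{The side information.} Consider only the lines that stay in $H_v$ throughout the period of $v$. Let $\mathcal A_v$ be the set of sites of $M_v$ whose lines end in $S_v$. Let $\mathcal B_v$ be the set of initially empty sites of $S_v$ whose lines end in $M_v$. A site $y\in\mathcal B_v$ is \emph{active} if $\tau_v(y)\in\mathcal A_v$ and $H_v$ has no mark in this period. Let $A_v$ be the image of the active sites under $\tau_v$, and let $B_v$ be the set of endpoints of their lines. An active line crosses its partner, so the two exchange contents. Thus the contents of $A_v$ are carried to $B_v$ by a bijection.

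The \emph{channel} of the edge $e$ from $v$ to $v'$ is $\Gamma_e=B_v\cap A_{v'}$, taken at the time separating the two periods. For a loose end, replace the missing set by the arc $I_i$ of the edge. Let $z_e$ be the number of particles in $\Gamma_e$. Let $\G$ be generated by
\begin{itemize}
\item the clocks, the unmodified coins, the marks and $\F^Y_t$;
\item the active sites, the sets $A_v$, and $\tau_v$ off the active sites;
\item the values $X_{jR^2}(x)$, $0\le j\le J$, outside the channels.
\end{itemize}

\emph{Proof of \textup{(a)}.} What remains hidden are the contents of the channels and the bijections $A_v\to B_v$. No channel meets $S_v$ at the beginning of the period of $v$. The lines from $A_v$ end up empty, and all lines other than the active ones and their partners have known contents at all times. Therefore, by induction over the periods, every choice of the hidden variables in which the bijections preserve contents reproduces the revealed data, including the marked paths. All these choices are equally likely.

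Let $z_v$ be the number of particles in $B_v$. It differs by known amounts from the sum of $z$ over the outgoing edges and from the sum over the incoming edges. There are $z_v!(|A_v|-z_v)!$ admissible bijections at $v$. So (a) holds with
$$
\omega_v(z)=\binom{|A_v|}{z_v}^{-1}\prod_e\binom{|\Gamma_e|}{z_e}.
$$
The product runs over the edges leaving $v$ and the bottom edges entering $v$. Here $z_v$ is expressed through the outgoing edges, and $\omega_v=0$ if the product vanishes.

\emph{Proof of \textup{(b)}.} Call $v$ \emph{unbalanced} if, at the beginning of its period, $|\sum_{x\in I}(X(x)-\frac12)|>R^{3/4}$ for some arc $I\subset H_v$.

Condition on $X_0$ and the earlier periods, suppose that $v$ is balanced, and ignore the marks. Rescale $H_v$ to $[0,2]$ and let $R\to\infty$. Any two lines are asymptotically independent Brownian motions, since they spend expected time $O(R)$ next to each other. First and second moments then give laws of large numbers for sums of bounded past-measurable weights over $\mathcal A_v$, and for the endpoints of the lines from $\mathcal B_v$. Given the lines, $A_v$ and the set of active sites are uniform subsets of $\mathcal A_v$ and $\mathcal B_v$. Their common size is hypergeometric, of order $R$, and the bijection between them is uniform. Hence there are continuous functions $\alpha,\beta$ on $[0,3/2]$, positive in the interior, such that
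\begin{equation}\label{lln}
\begin{gathered}
\frac1R\sum_{x\in A_v}g(x)-\frac1R\sum_{x\in M_v}g(x)\alpha(x/R),\\
\max_I\Big|\frac{|B_v\cap I|}R-\int_{I/R}\beta\Big|,\qquad
\max_I\Big|\frac1R\sum_{x\in B_v\cap I}\big(X'(x)-\tfrac12\big)\Big|
\end{gathered}
\end{equation}
tend to zero in conditional probability. The convergence is uniform in the past and in past-measurable $g$ with values in $[-1,1]$. Here $I$ runs over the subarcs of $M_v$ and $X'$ is the configuration at the end of the period.

We use this for $g=1$, for $g=X-\frac12$, and for their products with the indicators of $B_{v'}$, where $v'$ is a predecessor of $v$. In the first period we use the arcs $I_i$ in place of $B_{v'}$. Fix small $\delta_1,\delta_2>0$. Call a balanced hub \emph{faulty} if it has a mark, or $u_v>1-\delta_1$, or one of these finitely many errors \eqref{lln} exceeds $\delta_2$ in modulus.

The sets $M_v$ of adjacent hubs overlap in about $R/2$ sites. So if $v$ and its neighbours are balanced and not faulty, then $A_v$ and the channels occurring in $\omega_v$ have sizes of order $R$ and particle densities $\frac12+O(\delta_2)+o(1)$. Recall that $\binom a{b+1}/\binom ab=(a-b)/(b+1)$. For small $\delta_2$ and large $R$ we get $\omega_v(z')\ge(1-\delta_1)\omega_v(z)$ whenever $\|z'-z\|_\infty\le2K'$, and so $v$ is not bad.

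For large $R$ and then large $\sigma$, a hub is faulty with conditional probability at most $2\delta_1$. Given the past, this event depends only on the variables attached in its period to $v$ and to the sites and bonds touching $H_v$. Thus $n$ hubs at mutual distances greater than $2$ are all faulty with probability at most $(2\delta_1)^n$.

Imbalance has long range correlations. We use Liggett's inequality \cite[Proposition VIII.1.7]{Li}: for $g\ge0$,
$$
\E\Big(\prod_xg(x)^{X_s(x)}\Big|X_0\Big)\le\prod_x(p_sg)(x)^{X_0(x)},
$$
where $p_s$ is the semigroup of a single random walk. Let $S'$ be obtained from a scattered set by moving each hub by at most one step. For $v\in S'$ fix an arc $F_v\subset H_v$, and let $t_v$ be the beginning of the period of $v$.

A walk located in $H_v$ at time $t_v$ is in $H_{v'}$ at time $t_{v'}\ge t_v$ with probability at most $Cd(v,v')^{-1/2}$. This follows from the heat kernel bound when the distance is attained in time, and from Chebyshev's inequality otherwise. Let $T$ be the number of $v\in S'$ for which the walk is in $F_v$ at time $t_v$. Expanding $e^{\lambda T}$ in powers of $e^\lambda-1$ and ordering the visits in time gives, for small $\lambda>0$,
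$$
\sum_x(\E_xe^{\lambda T}-1)\le(\lambda+C\lambda^2)\sum_v|F_v|.
$$
Iterating Liggett's inequality and averaging over $X_0$, we obtain
$$
\E\exp\Big(\lambda\sum_{v\in S'}\sum_{x\in F_v}\big(X_{t_v}(x)-\tfrac12\big)\Big)\le e^{C\lambda^2R|S'|}.
$$
Take $\lambda=R^{-1/3}$ and sum over the choices of arcs. The probability that every hub of $S'$ is unbalanced by an excess of particles is at most $(CR^2e^{-R^{5/12}+CR^{1/3}})^{|S'|}\le(2\delta_1)^{|S'|}$. The same holds for a deficit, by symmetry.

If all hubs of $S$ are bad, each has an excess, a deficit or a fault at itself or at a neighbour. One of these three causes accounts for at least a third of them. The probability is therefore at most $15^{|S|}(2\delta_1)^{|S|/3}$.
\end{proof}

Call the edges adjacent to bad hubs \emph{frozen}, and let $D$ be the set of them. Let $f$ be the uniform distribution on $\{-K,\dots,K\}$, and let $f^+$ be its mixture with the uniform distribution on $\{-K',\dots,K'\}$, the latter having weight $\eta$. Put $f_e=f^+_e=\delta_0$ for $e\in D$, and $f_e=f$, $f_e^+=f^+$ otherwise. Let $P=\bigotimes f_e$ and $P^+=\bigotimes f_e^+$. These two measures are within $L^{-15}$ in total variation.

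For $\xi\in\Z^E$ write $s(\xi)=(\Div\xi,\Phi(\xi))$, and let $s+1$ mean that the last component is increased by one. Let $\mathsf m$ be the law of $s(\xi)$ under $P^+$. Finally, for an integer random variable $Z$ and a $\sigma$-algebra $\mathscr A$, define the odds
$$
O(Z|\mathscr A)=\frac{\P(Z=n+1|\mathscr A)}{\P(Z=n|\mathscr A)}\Big|_{n=Z}.
$$

\begin{lem}\label{compare}
For any bounded, convex, nonincreasing $\phi$ on $[0,\infty)$,
$$
\E\phi\big(O(N|\F^Y_t)\big)\le\E\sum_s\mathsf m(s)\,\phi\Big(\frac{\mathsf m(s+1)}{\mathsf m(s)}\Big).
$$
\end{lem}

\begin{proof}
If $\mathscr A\subset\mathscr A'$, then $\E(O(Z|\mathscr A')|\mathscr A,Z)\le O(Z|\mathscr A)$. By Jensen's inequality, $\E\phi(O(Z|\mathscr A))$ is nondecreasing in $\mathscr A$.

We flatten the weights $\omega_v$ with auxiliary variables, in the manner of \cite{ES}. Let $\xi_e$, $e\in E$, be i.i.d.\ with law $f^+$, independent of everything so far, and put
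$$
\zeta=z-\xi,\qquad\underline\omega_v=\min\{\omega_v(z'):\|z'-\zeta\|_\infty\le K'\}.
$$
Call $v$ \emph{closed} if $u_v\omega_v(z)>\underline\omega_v$, and let $E_c$ be the set of edges adjacent to closed hubs. Let $\mathscr H$ be generated by $\G$, $\zeta$, the set of closed hubs and $z|_{E_c}$. Given $\G$, the joint law of $z$, $\zeta$ and the closed set is proportional to
$$
\prod_ef^+(z_e-\zeta_e)\prod_{v\text{ not closed}}\underline\omega_v\prod_{v\text{ closed}}\big(\omega_v(z)-\underline\omega_v\big),
$$
subject to the constraint on $\Div z$. The last two products are $\mathscr H$-measurable. Hence, given $\mathscr H$, the vector $\xi$ has the i.i.d.\ law conditioned on the values of $\Div\xi$ and $\xi|_{E_c}$. This conditional law is measurable with respect to $\mathscr K=\sigma\{E_c,\Div\xi,\xi|_{E_c}\}\subset\mathscr H$. Since $N-\Phi(\xi)$ is $\mathscr H$-measurable,
$$
O(N|\mathscr H)=O(\Phi(\xi)|\mathscr H)=O(\Phi(\xi)|\mathscr K).
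$$

Let $\mathscr L$ be generated by $\Div\xi$, $\xi|_D$ and all the variables of Lemma \ref{hubs}. Every closed hub is bad, and whether a bad hub is closed depends on $\xi$ only through $\xi|_D$. So $\mathscr K\subset\mathscr L$, and
$$
\E\phi(O(N|\F^Y_t))\le\E\phi(O(N|\mathscr H))\le\E\phi(O(\Phi(\xi)|\mathscr L)).
$$
As $\xi$ is independent of the variables of Lemma \ref{hubs}, the last term is the right hand side of the claim.
\end{proof}

\subsection{Lifting the dual phases}
Write $\ee(x)=e^{2\pi\mathrm ix}$. For fixed $D$ let
$$
\Psi(\theta)=\prod_e\sum_n\sqrt{f_e(n)}\,\ee(n\theta_e),\qquad\theta\in[-\tfrac12,\tfrac12)^E,
$$
and let $\mathbb P$, $\mathbb E$ refer to the density $|\Psi|^2$. The \emph{phases} $\theta_e$ are independent and symmetric. Off $D$ their density is the Fej\'er kernel, so $\mathbb E\theta_e^2\le C/K$.

The \emph{faces} of the hub graph are the points $p=(i,j)$ with $i+j$ odd and $-1\le j\le J$. They form a diagonal square lattice, whose graph distance is $d$ and whose balls are denoted by $\Ball(p,r)$. Each $e\in E$ separates a left face from a right face in the next column. For a function $\varphi$ on the faces let $\nabla\varphi(e)=\varphi(\text{right})-\varphi(\text{left})$, and define $\partial$ by $\langle\partial\theta,\varphi\rangle=\langle\theta,\nabla\varphi\rangle$.

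Our aim is to recover $\partial\theta$ from its values modulo $1$, up to local errors of zero total charge. The grouping of charges into neutral clusters on successive scales goes back to \cite{FS}, and the procedure resembles the decoder of \cite{BH}.

Let $r_{k+1}=r_k^{1000}$, and let $k_*$ be the largest $k$ with $r_k\le L^\eps$, so that $r_{k_*}^{-q}\le L^{-30}$. Let $D_0$ be the set of faces bordering a frozen edge, and put
\begin{align*}
D_{k+1}&=\{p:\ D_k\cap\Ball(p,r_k^{60})\text{ has $m$ points at mutual distances}>r_k^{1/4}\},\\
D_k^+&=D_{k+1}\cup\{p:d(p,D_k)\le r_k^7\}.
\end{align*}

\begin{lem}\label{sparse}
Let $k\le k_*$, and let $\delta$ in Lemma \ref{hubs} be small in terms of $r_0$ and $q$.
\begin{enumerate}
\item[(a)] $\P(p\in D_k)\le r_k^{-q}$ for every face $p$.
\item[(b)] Let $\Sigma$ be a connected set of faces with $|\Sigma|\ge r_k$ and $|\Sigma\cap D_k|\le r_k^{-1/4}|\Sigma|$. Then $|\Sigma\cap D_j^+|\le r_j^{-40}|\Sigma|$ for all $j<k$.
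\end{enumerate}
\end{lem}

\begin{proof}
(a) We count embedded trees, as in \cite{Ra}. A point of $D_k$ is the root of an $m$-ary tree of height $k$ with leaves in $D_0$. The children of a node of height $j+1$ lie within $r_j^{60}$ of it and more than $r_j^{1/4}$ from each other. Each leaf is next to a bad hub. Since $m\ge 2000$, the number of choices of the tree and these hubs is at most
$$
4^{m^k}\prod_{j<k}r_j^{121m^{k-j}}\le(4r_0^{242})^{m^k}.
$$
Hubs descending from different children of a node of height $j+1$ are at least $r_j^{1/4}/2$ apart. As $\sum_j2m^{j+1}r_j^{-1/8}\le1/10$ for large $r_0$, the $m^k$ hubs form a scattered set. So the probability is at most $(4r_0^{242}\delta)^{m^k}\le r_k^{-q}$.

(b) Use downward induction on $j$. By the hypothesis or by the previous step, $|\Sigma\cap D_{j+1}|\le r_{j+1}^{-1/4}|\Sigma|$. Take a maximal $r_j^{60}/2$-separated subset of $\Sigma\setminus D_{j+1}$. Because $\Sigma$ is connected, this subset has at most $4r_j^{-60}|\Sigma|$ points. The ball of radius $r_j^{60}/2$ around each of them contains at most $Cr_j^{14}$ faces within $r_j^7$ of $D_j$. Hence $|\Sigma\cap D_j^+|\le(r_j^{-250}+Cr_j^{-46})|\Sigma|$.
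\end{proof}

\begin{prop}\label{lift}
Fix $D$. There are real fields $\chi^k$ and integer fields $\mu^k$ on the faces, $k\le k_*$, and integer fields $\kappa^k$ on $E$, $k<k_*$, all odd functions of $\theta$ almost everywhere, such that
$$
\chi^k=\partial\theta^k+\mu^k,\qquad\text{where }\ \theta^k=\theta+\sum_{j<k}\kappa^j,
$$
and the following hold.
\begin{enumerate}
\item[(i)] $\chi^k$ is a function of $\partial\theta$ modulo $1$.
\item[(ii)] $\|\mu^k\|_\infty\le2^{k+1}$ and $\|\kappa^k\|_\infty\le r_k^8$. The values of $\chi^{k+1},\mu^{k+1},\kappa^k$ at a point depend only on the phases within distance $r_k^7$.
\item[(iii)] $\mathbb P(\mu^k(p)\ne0)\le r_k^{-q}$ if $p\notin D_k$, and $\mathbb P(\kappa^k_e\ne0)\le r_k^{15-q}$ if $e$ borders a face outside $D_k^+$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi^0$ be the representative of $\partial\theta$ in $[-\frac12,\frac12)$ and let $\mu^0=\chi^0-\partial\theta$. If $\mu^0(p)\ne0$, some adjacent phase has modulus at least $1/8$. For $p\notin D_0$ this has probability at most $C/K\le r_0^{-q}$.

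\emph{The step from $k$ to $k+1$.} Write $r=r_k$. An \emph{$x$-component} of a set is a connected component when points at distance at most $x$ are linked. A field is \emph{sparse} if its support is covered by $2m$ balls of radius $r$. A \emph{test} is a function
$$
\varphi_S(p)=\min\Big(1,\frac{\log^+(r^2/d(p,S))}{\log r}\Big),
$$
where $S$ is a set of at most $4m$ faces, of diameter at most $r^3$. It equals $1$ within distance $r$ of $S$ and vanishes beyond distance $r^2$. A field $\chi$ \emph{passes} it if $|\langle\chi,\varphi_S\rangle|<1/2$. Distances to a test are measured to its support.

The \emph{islands} are the $r^5$-components of the union of the supports of the tests failed by $\chi^k$. A \emph{correction} for an island $I$ of diameter at most $r^6$ is a sparse integer field $\hat\mu$ such that
\begin{itemize}
\item $\|\hat\mu\|_\infty\le2^{k+1}$, and $\hat\mu$ is supported within $r^4$ of $I$;
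\item $\chi^k-\hat\mu$ passes all tests within $2r^4$ of $I$.
\end{itemize}
Whenever a correction exists, select one by a rule depending only on $I$ and on $\chi^k$ within $3r^4$ of $I$. This restriction of $\chi^k$ is nonzero, so the rule can be taken odd. Subtract all the selected corrections from $\chi^k$ to obtain $\chi^{k+1}$.

Let $\nu=\chi^{k+1}-\partial\theta^k$. Call a $4r^2$-component of its support \emph{neutral} if it has diameter at most $r^3$ and $\nu$ sums to zero on it. In each neutral component, route the charges to a fixed face of the component along fixed shortest paths. This writes the neutral part of $\nu$ as $\partial\kappa^k$. Let $\mu^{k+1}$ be the rest of $\nu$. The decomposition, the oddness, (i) and (ii) follow directly from the construction.

\emph{A deterministic claim.} Suppose that $\mu^k$ is sparse in $\Ball(p,r^7)$ and that $\partial\theta^k$ passes all tests supported there. We claim that $\mu^{k+1}(p)=0$. The argument involves only points of this ball.

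A test failed by $\chi^k$ meets the support of $\mu^k$, so the islands near $p$ have diameter at most $Cr^5\le r^6$. Call the $2r^3$-components of this support \emph{clumps}. They have diameter at most $r^4$, and a test meets at most one of them. The restriction of $\mu^k$ to the clumps meeting an island $I$ is a correction for $I$. Indeed, after it is subtracted, a test meeting one of these clumps sees only $\partial\theta^k$. Any other test within $2r^4$ of $I$ still sees $\chi^k$. If it failed, its support would lie in $I$ and meet a clump, which is a contradiction.

So every island near $p$ gets a correction, and $\chi^{k+1}$ passes all tests within $r^4$ of $p$. In $\Ball(p,r^4)$ at most one correction is present, so there the support of $\nu$ is covered by $4m$ balls of radius $r$. If $\nu(p)\ne0$, its component has diameter at most $Cr^2$. Let $S$ be the set of centres of the balls meeting this component. Then $\varphi_S$ equals $1$ on the component and $0$ on the rest of the support. The total charge of the component is the integer $\langle\chi^{k+1}-\partial\theta^k,\varphi_S\rangle\in(-1,1)$. So the component is neutral, which proves the claim.

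If in addition $\mu^k=0$ in the ball, there are no islands near $p$, and $\kappa^k$ vanishes on the edges bordering $p$.

\emph{Probability estimates.} Let $p\notin D_{k+1}$. If $\mu^k$ is not sparse in $\Ball(p,r^7)$, then it is nonzero at $m$ points of this ball outside $D_k$, at mutual distances greater than $r$. By (ii) these values are independent. So this has probability at most $(r^{15-q})^m\le\frac12r_{k+1}^{-q}$.

Next, let $\varphi_S$ be a test supported in the ball, and put
$$
a=2(1000q+60m+2),\qquad b=a\log r\,\nabla\varphi_S.
$$
Then $|b_e|\le Ca/(r+d(e,S))$ and $\|b\|^2\le Ca^2\log r$. Every ball of radius $r$ centred in $\Ball(p,2r^7)$ contains at most $Cr^{1/2}$ points of $D_k$, so Lemma \ref{sparse}(b) applies to it. Cover the dyadic annuli around $S$ by such balls. We find that the edges bordering $D_j^+$, $j<k$, contribute at most $Cr_j^{-40}a^2\log r$ to $\|b\|^2$. Similarly, the frozen edges contribute at most $Cr_0^{-1/4}a^2\log r$.

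For each $j<k$, split $E$ into at most $Cr_j^{14}$ classes within which the $\kappa^j_e$ are independent. Apply H\"older's inequality with exponent $r_j^{15}$ for each class and exponent $2$ for $\theta$. A symmetric variable $Z$ with $|Z|\le1$ satisfies $\mathbb Ee^Z\le\exp(\mathbb EZ^2)$, and $r_j^{15}|b_e\kappa^j_e|\le1$. Therefore
\begin{align*}
\log\mathbb Ee^{\langle b,\theta^k\rangle}
&\le2\sum_eb_e^2\,\mathbb E\theta_e^2+\sum_{j<k}r_j^{31}\sum_eb_e^2\,\mathbb P(\kappa^j_e\ne0)\\
&\le Ca^2\log r\,\Big(K^{-1}+r_0^{-1/4}+\sum_jr_j^{31}\big(r_j^{15-q}+r_j^{-40}\big)\Big)\le\log r
\end{align*}
for large $r_0$ and $K$. So $\partial\theta^k$ fails the test with probability at most $2r^{1-a/2}$. There are at most $r^{60m}$ tests in the ball, so it fails one of them with probability at most $\frac12r_{k+1}^{-q}$. Together with the claim, this gives (iii) for $\mu^{k+1}$. For $p\notin D_k^+$, a union bound for the event that $\mu^k\neq0$ somewhere in $\Ball(p,r^7)$ gives (iii) for $\kappa^k$.
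\end{proof}

\subsection{Adding a particle}
From now on $r=r_{k_*}$. Let $g(p)=i/(2\ell)$ modulo $1$ for $p=(i,j)$, and define
\begin{equation}\label{U}
U(\theta)=\ee\Big(\frac1{2\ell}\sum_e\theta_e+\langle g,\chi^{k_*}-\partial\theta\rangle\Big)
=\ee\Big(\frac1{2\ell}\sum_e\theta^{k_*}_e+\langle g,\mu^{k_*}\rangle\Big).
\end{equation}
The two expressions agree because $\nabla g=1/(2\ell)$ modulo $1$. For the same reason the first one is a $\Z^E$-periodic function on $\Real^E$. The use of a phase estimate to show that a number is uncertain follows the duality between phase and bit errors in quantum coding, cf.\ \cite{Re}.

Attach the loose ends at the bottom and at the top to two new vertices $-$ and $+$. For a real function $\psi$ on the vertices, let $d\psi(e)$ be its increment along $e$. Then $\partial d\psi=0$ and $\sum_ed\psi(e)=2\ell(\psi_+-\psi_-)$, so
$$
U(\theta+d\psi)=\ee(\psi_+-\psi_-)U(\theta).
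$$
Under these translations the character $\ee(\langle\xi,\theta\rangle)$ is multiplied by $\ee(\langle\xi,d\psi\rangle)$. As a function of $\psi$, this factor determines and is determined by $s(\xi)$. Hence multiplication by $U$ maps the closed span of the characters with $s(\xi)=s$ unitarily onto that of the characters with $s(\xi)=s+1$.

Let $Q(\xi)$ be the squared modulus of the Fourier coefficient of $U\Psi$ at $\xi$. Since the coefficients of $\Psi$ are $\sqrt{P(\xi)}$, we conclude that
\begin{equation}\label{shift}
\text{the law of $s(\xi)$ under $Q$ is the law of $s(\xi)+1$ under $P$.}
\end{equation}

Let $\mathbb E_e$ denote averaging over $\theta_e$, and let $\iota_e=\mathbb E|U-\mathbb E_eU|^2$. Resample $\theta_e$ and use the second expression in \eqref{U}. At most $r_j^{15}$ of the variables $\kappa^j_{e'}$ can change. After averaging over $D$, each of them is nonzero with probability at most $2r_j^{15-q}$, by Proposition \ref{lift}(iii) and Lemma \ref{sparse}(a). So the change in their sum has $L^2$-norm at most $2r_j^{23}(2r_j^{15-q})^{1/2}\le r_j^{-1}$. The field $\mu^{k_*}$ changes with probability at most $Cr^{2-q}\le L^{-29}$. Thus
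\begin{equation}\label{infl}
\E\iota_e\le C\ell^{-2},\qquad\E\sum_e\iota_e\le Ct/L.
\end{equation}

By Parseval's identity, $\sum_\xi\sqrt{P(\xi)Q(\xi)}\ge|\mathbb EU|$. By the Efron-Stein inequality, $1-|\mathbb EU|^2\le\sum_e\iota_e$. Therefore the total variation distance between $P$ and $Q$ is at most $(\sum_e\iota_e)^{1/2}$.

Any distribution $(p_n)$ on $\Z$ satisfies $\max_np_n\le\sum_n(p_n-p_{n+1})^+$. Lemma \ref{compare} with $\phi(x)=(1-x)^+$, together with \eqref{shift} and \eqref{infl}, now gives
$$
\mathcal P(t)\le\E\sum_s\big(\mathsf m(s)-\mathsf m(s+1)\big)^+\le C\sqrt{t/L}+2L^{-15}.
$$
Since $\mathcal P$ is nondecreasing and at most one, \eqref{fuzzy} follows for all $t\ge1$. \qed

\section{Application to filter stability}\label{sec3}

\subsection{A brief survey}
Atar and Zeitouni \cite{AZ} related the stability index of a finite filter to the Lyapunov exponents of the Zakai equation. For ergodic signals the index is negative, and criteria for stability of nonergodic signals are also known \cite{BCL}. In \cite{Ch} the index is computed for two states and estimated as $\sigma\to0$ and $\sigma\to\infty$. These results concern a fixed state space, whereas here $L\to\infty$ at a fixed noise level.

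Rebeschini and van Handel \cite{RvH} showed that stability of an infinite dimensional filter can undergo a phase transition, in a model with an Ising symmetry. For the monitored exclusion process the evidence has come from field theory and numerics \cite{Ag,Ba1,Ba2}; see also \cite{GMV,NJ}.

The Kosterlitz-Thouless phase of classical spin and height models was established by Fr\"ohlich and Spencer \cite{FS}. Garban and Sep\'ulveda \cite{GS} extended their method to a reconstruction problem for the Gaussian free field. Our conditional laws are not Gaussian, have hard constraints, and contain defects with long range correlations. Recovery of phases from noisy differences is studied in \cite{AMMSS}, where long range order is obtained in dimensions three and higher. In dimension two there is no such order, and Proposition \ref{lift} recovers only the charges.

\subsection{Lyapunov exponents and the Furstenberg-Khasminskii formula}
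We have $\pi^k_t=\rho^k_t/|\rho^k_t|$, where $\rho^k$ solves the Zakai equation
$$
d\rho^k_t=\Lambda^*\rho^k_tdt+\sigma^{-2}\sum_x\diag(h_x)\rho^k_t\,dY_t(x),\qquad\rho^k_0=\pi^k_0.
$$
Let $T^k(s,t)$ be its fundamental matrix on the configurations with $k$ particles. Let $\P_n$ and $\E_n$ denote conditioning on $N=n$. The following is a version of the ergodic theorem and the formula of \cite{Ch} for two filters.

\begin{prop}\label{FK}
Under $\P_n$, the time averages of $(X,\pi^n,\pi^k)$ converge to a nonrandom law $\M_{n,k}$, and the limits $\lambda_{n,k}=\lim t^{-1}\log|\rho^k_t|$ exist and are nonrandom. They satisfy
\begin{equation}\label{fk}
\lambda_{n,n}-\lambda_{n,k}=\frac1{2\sigma^2}\int\|u(h)-\bar u(h)\|^2\,\M_{n,k}(dx,du,d\bar u).
\end{equation}
Moreover, for $\sigma\ge1$ and $t\ge1$,
\begin{equation}\label{block}
\big|t\lambda_{n,k}-\E_n\log|\rho^k_t|\big|\le CL^3.
\end{equation}
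\end{prop}

\begin{proof}
Under $\P_n$, the signal and the increments of $W$ form a stationary mixing process, which we extend to negative times. The matrices $T^k(j,j+1)$ have positive entries, so by Birkhoff's theorem each is a strict contraction of Hilbert's projective metric, with bounded image. By the ergodic theorem the product of the contraction coefficients tends to zero. Thus the filter started in the remote past converges to a stationary solution $\tilde\pi^k$, and $|\pi^k_t-\tilde\pi^k_t|\to0$. The process $(X,\tilde\pi^n,\tilde\pi^k)$ is ergodic, and we take $\M_{n,k}$ to be its law at a fixed time.

By It\^o's formula,
$$
d\log|\rho^k_t|=\sigma^{-2}\langle\pi^k_t(h),dY_t\rangle-\tfrac12\sigma^{-2}\|\pi^k_t(h)\|^2dt.
$$
Under $\P_n$ the filter $\pi^n$ is the conditional law of the signal, so $dY_t=\pi^n_t(h)dt+\sigma d\bar W_t$ with a Brownian motion $\bar W$. This gives the existence of $\lambda_{n,k}$, and
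\begin{equation}\label{lr}
\log\frac{|\rho^n_t|}{|\rho^k_t|}=M_t+\frac12\langle M\rangle_t,\qquad
M_t=\frac1\sigma\int_0^t\langle\pi^n_s(h)-\pi^k_s(h),d\bar W_s\rangle.
\end{equation}
Since $\langle M\rangle_t\le Lt/\sigma^2$, we have $M_t/t\to0$, and \eqref{fk} follows.

Let $c_t^-$ and $c_t^+$ be the smallest and the largest column sums of $T^k(0,t)$. Then $c_t^-\le|\rho^k_t|\le c_t^+$. Sampling the growth at the multiples of $t$ gives $\E_n\log c^-_t\le t\lambda_{n,k}\le\E_n\log c^+_t$. The ratio $c_t^+/c_t^-$ is at most the ratio of the largest to the smallest entry of $T^k(0,1)$.

By the Kallianpur-Striebel formula, each of these at most $4^L$ entries is a transition probability times an average $Z$ of Girsanov densities, and $\E_nZ^{\pm1}\le e^{2L}$. Any two configurations with $k$ particles are connected by at most $L^2$ exchanges, so the transition probabilities are at least $e^{-L}/(L^2)!$. Hence $\E_n\log(c_t^+/c_t^-)\le CL^3$.
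\end{proof}

The entries of $u(h)-\bar u(h)$ in \eqref{fk} lie in $[-1,1]$ and sum to $n-k$. So for $k\ne n$ the right hand side of \eqref{fk} lies between $1/(2\sigma^2L)$ and $L/(2\sigma^2)$. The probabilities $p_k=\P(N=k|\F^Y_t)$ are proportional to $\binom Lk|\rho^k_t|$, and $|\pi_t-\pi_t^N|=2(1-p_N)$. Consequently
\begin{equation}\label{gam}
-\gamma=\min_{k\ne N}(\lambda_{N,N}-\lambda_{N,k})\in\Big[\frac1{2\sigma^2L},\frac L{2\sigma^2}\Big].
\end{equation}
Also $\E(1-p_N)=\E\sum_kp_k(1-p_k)\le2(1-\mathcal P(t))$. So \eqref{sharp} and the Borel-Cantelli lemma give $\gamma\le-1$ for $\sigma\le\sigma_0$.

\subsection{The stability index in the fuzzy phase}
It remains to prove \eqref{gapless}. Take $t=JR^2\in[L^4,2L^4]$ and keep the notation of Section \ref{sec2}. On this horizon $Q$ need not be close to $P$ in total variation, and we use relative entropy instead. The obstacle is that $Q$ may charge values outside the support of $P$. Let
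$$
V=\{e:f_e(\xi_e)=0\}
$$
be the set of \emph{violations}, and let $V^+$ be the set of edges within $6000r$ of $V$. Then $|V^+|\le Cr^2|V|$.

Let $\Pi_e$ be the projection onto the Fourier modes with $f_e(\xi_e)=0$. It annihilates $(\mathbb E_eU)\Psi$, so
\begin{equation}\label{viol}
Q(e\in V)\le\iota_e.
\end{equation}

\begin{lem}\label{repair}
Suppose $D_{k_*}=\emptyset$. With $Q$-probability at least $1-L^{-20}$, there is $\tilde\xi$ in the support of $P^+$ that agrees with $\xi$ off $V^+$ and satisfies $s(\tilde\xi)=s(\xi)$.
\end{lem}

\begin{proof}
By Proposition \ref{lift}(ii) and (iii), $\iota_e\le Cr^2\ell^{-2}+Cr^{2-q}\le1/L$. By the first expression in \eqref{U}, $U$ is a product of unimodular functions, each depending on the phases in a ball of radius $r$. Hence the operator $U^*\Pi_eU$ acts only on the variables within $3r$ of $e$. As $\Psi$ is a product, violations at mutual distances greater than $10r$ are independent under $Q$. So, with probability at least $1-CL^5(Cr^4/L)^{100}\ge1-L^{-20}$, no ball of radius $r^2$ contains $100$ such violations. Assume this.

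Surround the points of a maximal $10r$-separated subset of $V$ by squares of radius $20r$. Repeatedly replace two rectangles at distance at most $10r$ by their bounding rectangle. A rectangle made of $i$ squares has diameter at most $50ir$. The first one with $i\ge100$ would have $i<200$ and would fit in a ball of radius $r^2$, which is excluded. We end with rectangles of diameter at most $5000r$, more than $10r$ apart, that cover $V$ with a margin.

Let $B$ be one of them and let $B^+$ be its $4r$-neighbourhood. By \eqref{shift} there is $\xi^0$ in the support of $P$ with $\Div\xi^0=\Div\xi$. Therefore $\xi-\xi^0=\nabla H$ on $B^+$, for an integer function $H$ on the faces. Let $d_D$ be the path pseudometric on $B^+$ in which frozen edges have length $0$ and the others have length $1$. Off $V$, the modulus of $\nabla H(e)$ is at most $2K$ times the length of $e$.

Let $B'$ be the set of faces of $B^+$ at distance at least $2r$ from $B$. We claim that $H$ is $(K'-K)$-Lipschitz on $B'$ for $d_D$. Take a self-avoiding $d_D$-geodesic between two points of $B'$. If it avoids $B$, there is nothing to prove. Otherwise it has at least $2r$ edges, and so its length is at least $r$ by Lemma \ref{sparse}(b). Replace the part between its first and last visits to $B$ by a path along the boundary of $B$ that avoids $V$ and has at most $30000r$ edges. This is possible because $B$ does not touch both ends of the cylinder. The length grows by a factor of at most $30001$, and the claim follows.

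On $B^+$ put
$$
\tilde H(p)=\min_{p'\in B'}\big(H(p')+(K'-K)d_D(p,p')\big).
$$
The function $\tilde H-H$ vanishes on $B'$. Extend it by zero and add its gradient to $\xi$. This preserves the divergence and the flux. On $B^+$ the result is $\xi^0+\nabla\tilde H$, which is bounded by $K'$ and vanishes on $D$. Doing this for every rectangle gives $\tilde\xi$.
\end{proof}

\begin{proof}[Proof of \eqref{gapless}]
\emph{Step 1: entropy of $Q$.} Let $\bar\xi$ be obtained from $\xi$ by replacing the violating coordinates with a symbol $*$, and let $\bar Q$ be its law under $Q$. Put $\bar f_e=(1-\eta)f_e+\eta\delta_*$ and $\bar P=\bigotimes\bar f_e$.

Let $Q_e$ be the conditional law of $\xi_e$ given the other coordinates. The Fourier coefficients of $(\mathbb E_eU)\Psi$ equal $\sqrt{f_e(\xi_e)}$ times a function of the other coordinates. So the mean squared distance from the unit vector $\sqrt{Q_e}$ to the line through $\sqrt{f_e}$ is at most $\iota_e$, and
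$$
\E_Q\big\|\sqrt{Q_e}-\sqrt{f_e}\big\|^2\le2\iota_e.
$$
Merging the violating values into $*$ does not increase this distance.

Write $\mathcal D$ for the relative entropy. If $\beta\ge\eta$ on a finite set, then $\mathcal D(\alpha\|\beta)\le C\log(1/\eta)\|\sqrt\alpha-\sqrt\beta\|^2$ for any distribution $\alpha$ on it. In the chain rule for $\mathcal D(\bar Q\|\bar P)$, each term can only increase when we condition on all the other coordinates of $\xi$. Hence
\begin{equation}\label{ent}
\mathcal D(\bar Q\|\bar P)\le C\log L\sum_e(\iota_e+\eta).
\end{equation}

\emph{Step 2: the odds.} The function $\phi(x)=\log^+\big(1/(x+e^{-L^6})\big)$ is convex, nonincreasing and bounded by $L^6$. Put $\mathsf m'(s)=\mathsf m(s-1)$. Let $F(s)=\phi(\mathsf m(s)/\mathsf m'(s))$ where $\mathsf m'(s)>0$, and $F(s)=0$ elsewhere. The sum in Lemma \ref{compare} equals $\sum_s\mathsf m'(s)F(s)$, and $\sum_s\mathsf m(s)e^{F(s)}\le2$.

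Let $G(\bar\xi)$ be the maximum of $F(s(\tilde\xi))$ over all $\tilde\xi$ in the support of $P^+$ that agree with $\bar\xi$ off $V^+$. If $D_{k_*}=\emptyset$, then \eqref{shift} and Lemma \ref{repair} give
$$
\sum_s\mathsf m'(s)F(s)\le\E_{\bar Q}G+L^6(L^{-15}+L^{-20}).
$$

On the support of $f_e$ we have $\bar f_e\le f^+_e$, and all atoms of $f_e^+$ are at least $\eta/(2K'+1)$. Bound the maximum in $G$ by a sum and group the terms according to $V$. For $c=Cr^2\log L$ with $C$ large, this gives
$$
\E_{\bar P}e^{G-c|V|}\le\sum_{V\subset E}e^{-c|V|}\Big(\frac{2K'+1}\eta\Big)^{|V^+|}\sum_s\mathsf m(s)e^{F(s)}\le2\sum_{V\subset E}L^{-5|V|}\le2e.
$$
The entropy inequality now yields $\E_{\bar Q}G\le\mathcal D(\bar Q\|\bar P)+c\,\E_Q|V|+2$.

By Lemma \ref{sparse}(a), $\P(D_{k_*}\ne\emptyset)\le CL^{-25}$, so this event contributes at most $CL^{-19}$. Combining Lemma \ref{compare} with \eqref{infl}, \eqref{viol} and \eqref{ent}, we obtain
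\begin{equation}\label{odds}
\E\phi(O_t)\le CL^{3+2\eps}\log L,\qquad\text{where }\ O_t=O(N|\F^Y_t).
\end{equation}

\emph{Step 3: the Lyapunov exponents.} On $\{N<L\}$,
$$
O_t=\frac{L-N}{N+1}\,\frac{|\rho_t^{N+1}|}{|\rho_t^N|}.
$$
By \eqref{lr} and the bound on $\langle M\rangle_t$, we have $\E(1/O_t;N<L)\le Le^{Lt}\le Le^{2L^5}$. Since $-\log x\le\phi(x)+e^{-L^6}/x$, the bound \eqref{odds} implies
$$
\E\Big(\log\frac{|\rho_t^N|}{|\rho_t^{N+1}|};\,N<L\Big)\le CL^{3+2\eps}\log L.
$$
Apply \eqref{block} and divide by $t\ge L^4$. By \eqref{gam},
$$
\E|\gamma|\le CL^{-1+2\eps}\log L+L2^{-L}.
$$
As $\eps$ was arbitrary, this proves \eqref{gapless} and completes the proof of Theorem \ref{thm2}.
\end{proof}

\begin{cor}
There is a critical noise level $\sigma_c\in(0,\infty)$ such that $\varliminf_{L\to\infty}\E|\gamma|$ is positive for $\sigma<\sigma_c$ and zero for $\sigma>\sigma_c$.
\end{cor}

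\begin{proof}
By \eqref{lr}, $\lambda_{n,n}-\lambda_{n,k}$ is the relative entropy rate between the laws of $Y$ under $\P_n$ and $\P_k$. Adding independent noise cannot increase it, so $\E|\gamma|$ is nonincreasing in $\sigma$. Now apply Theorem \ref{thm2}.
\end{proof}

\begin{rem}
In the proof of \eqref{fuzzy}, the observations enter only through the marks. The bound therefore also holds when each site is measured exactly at the times of an independent Poisson process of sufficiently small rate. This is the continuous time form of the projective measurements in \cite{Ag}.
\end{rem}

\section{Conclusions}

The filter of the one-dimensional exclusion process has two phases. With accurate observations it finds the number of particles in logarithmic time, and its stability index stays away from zero as the ring grows. With noisy observations its learning time has the same order in $L$ as that of simple averaging, and the Lyapunov gap of the Zakai equation closes. This establishes the charge sharpening transition for the continuous time classical model, with the predicted linear learning time in the fuzzy phase.

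Our arguments do not determine the behaviour at $\sigma_c$, and they do not show that \eqref{fuzzy} holds for all $\sigma>\sigma_c$. It also remains open whether the factor $L^\eps$ in \eqref{gapless} can be removed.

\end{document}
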